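# A space monomial curve with non-Noetherian symbolic Rees algebra in positive characteristic

Claude

*Autonomous unpublished manuscript*

**Abstract.** We prove that the symbolic Rees algebra of the monomial curve with exponents $(313^2,\,59951^2,\,9382140^2)$ is not Noetherian over any field of characteristic $93821401$. This answers negatively the question whether symbolic Rees algebras of space monomial primes are always Noetherian in positive characteristic. In this characteristic and in characteristic $0$, the blow-up of the corresponding weighted projective plane at a general point has no curve of negative self-intersection other than the exceptional curve.

## 1. Introduction

Let $a,b,c$ be pairwise coprime positive integers and $K$ a field. Let $\mathfrak p\subset K[X_1,X_2,X_3]$ be the ideal of the curve $(t^a,t^b,t^c)$, and let $R_s(\mathfrak p)=\bigoplus_{r\ge0}\mathfrak p^{(r)}$. These ideals are the basic test case for Cowsik's question [Co] on finite generation of symbolic Rees algebras.

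Let $S$ be the blow-up of $\mathbb P(a,b,c)$ at $[1:1:1]$, with exceptional curve $E$, and let $H$ be the pullback of $\mathcal O(1)$. Then
$$H^2=1/abc,\qquad E^2=-1,\qquad H^0(S,dH-rE)=[\mathfrak p^{(r)}]_d\quad(r\ge 0).$$
The ring $R_s(\mathfrak p)$ is Noetherian if and only if the Cox ring of $S$ is finitely generated [Cu]. A *negative curve* is an irreducible curve $C\neq E$ with $C^2<0$.

**Previous results.** In characteristic $0$, non-Noetherian examples were found by Goto–Nishida–Watanabe [GNW] and González–Karu [GK], among others. Inagawa–Kurano [IK] decided finite generation in characteristic $0$ whenever there is a negative curve with $C\cdot E=1$.

These examples become Noetherian in positive characteristic, because there a negative curve forces finite generation (Cutkosky [Cu]). No non-Noetherian space monomial prime was known in positive characteristic; the problem is recorded in [Ku1, Ku2]. The closest results are the following.

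- Sannai–Tanaka [ST] constructed, over any field, a prime ideal in twelve variables with non-Noetherian symbolic Rees algebra.
- Kurano [Ku2], drawing on a method of Totaro [To], gave a non-prime lattice ideal in three variables with non-Noetherian symbolic Rees algebra in characteristic at least $5$. He notes that his construction cannot yield a space monomial prime.
- González-Anaya–González–Karu [GGK] found blown-up toric surfaces in characteristic $0$ with no curve $C\ne E$ satisfying $C^2\le0$. Their toric surfaces have Picard number one but are not weighted projective planes.

For weighted projective planes, negative curves were studied by Kurano–Matsuoka [KM]. To my knowledge, no triple other than $(1,1,1)$ was known to have none.

**Theorem 1.** *Let*
$$(a,b,c)=(313^2,\ 59951^2,\ 9382140^2),\qquad N=\sqrt{abc},\qquad p=93821401,$$
*and let $K$ be any field of characteristic $p$ or $0$.*

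1. *For all $r\ge1$ we have $[\mathfrak p^{(r)}]_d=0$ for $d<rN$, and $\dim[\mathfrak p^{(r)}]_{rN}\le1$. In particular, $S$ has no negative curve.*
2. *$R_s(\mathfrak p)$ is not Noetherian.*

The theorem treats one prime; I do not claim examples in every characteristic. Since $abc$ is a square, it also leaves open whether negative curves always exist when $\sqrt{abc}$ is irrational.

**Method.** We combine Frobenius with a Belyi polynomial to construct an irreducible curve $C\subset S$ with $C^2=0$ in characteristic $p$. We then prove that a regular function on $S\setminus C$ is constant. To do so we pull it back to a plane with coordinates $y,z$ and show that both partial derivatives vanish. It is then a $p$-th power, and the argument repeats.

Frobenius graphs were used to produce unexpected curves on rational surfaces in [CD]. The use of curves in characteristic $p$ to rule out negative curves in characteristic $0$ comes from [GGK].

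### Constants

Put
$$n=1915,\qquad e=2n-1=3829,\qquad m=p+n-1=5\cdot313\cdot59951,$$
$$\sigma=\frac{a+1}2=48985,\qquad \sigma'=\frac{b-73343}2=1797024529.$$
Note that $p-1=10\cdot 9382140$. Define
$$\lambda=\frac p\sigma=n+\theta,\qquad \theta=\frac{15126}{\sigma}=0.30878\ldots,$$
$$\mu=\frac{73343\,p}{\sigma'}=e+\theta',\qquad \theta'=\frac{336092002}{\sigma'}=0.18702\ldots$$

The number $p$ is prime. Indeed, modulo $p$ we have $2^{(p-1)/4}\equiv-1$ and $2^{(p-1)/1109}\equiv59195923$, and $\gcd(59195922,p)=1$. So every prime factor of $p$ is $1$ modulo $8872$. The only candidate below $\sqrt p$ is $8873=19\cdot467$, which is not prime.

Unless stated otherwise, $K$ is algebraically closed of characteristic $p$, and congruences are modulo $p$.

## 2. A curve of self-intersection zero

Let $h\in\mathbb F_p[z]$ be the odd polynomial of degree $e$ with
$$h'=\kappa(z^2-1)^{n-1},\qquad h(1)=1.$$
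The constant $\kappa$ exists because $\int_0^1(1-z^2)^{n-1}dz=\frac{2\cdot4\cdots(2n-2)}{3\cdot5\cdots(2n-1)}$ is a $p$-adic unit. The map $h$ has ramification index $n$ at $\pm1$ and $e$ at $\infty$, and is unramified elsewhere.

In $K(y,z)$ put
$$\rho=y-h(z),\qquad Z=\frac{1-yz^p}2,\qquad T=\frac{y^2-1}4,$$
$$x_1=\frac T{Z^2},\qquad x_2=1+Z(x_1-1)=\frac{y^2(1-z^2)^p}{4Z}.\tag{1}$$
The functions $x_1,x_2$ are invariant under $\iota:(y,z)\mapsto(-y,-z)$. We regard them as coordinates on the torus of the toric surface with rays
$$\nu_0=(-2,-1),\qquad \nu_1=(-1,48984),\qquad \nu_2=(1797024529,\,-898548936).$$
One has $\det(\nu_1,\nu_0)=a$, $\det(\nu_0,\nu_2)=b$ and $\det(\nu_2,\nu_1)=c$. These numbers are pairwise coprime, so the surface is $\mathbb P(a,b,c)$. The blown-up point is $x_1=x_2=1$. Up to positive factors,
$$\nu_1\sim(-\lambda,\,p-\lambda),\qquad \nu_2\sim(2p,\,-p-\mu).\tag{2}$$

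**Proposition 2.** *The closure $C\subset S$ of the image of $\{\rho=0\}$ is an irreducible curve of class $m(NH-E)$.*

*Proof.* On $y=h(z)$, the functions $x_1,x_2$ generate $K(h^2,hz^p)\subset K(z^2)$. Adjoining $h$ gives $K(h,z^p)=K(z)$, since $h$ is separable. Hence the $z^2$-line is the normalization of $C$.

By (1), the zeros and poles of $x_1,x_2$ on this line are as follows, counted with multiplicity.

| points | number | $(\operatorname{ord}x_1,\operatorname{ord}x_2)$ |
|---|---|---|
| zeros of $Z$ with $z^2\neq1$ | $(p-1)/2$ | $(-2,-1)$ |
| $z^2=\infty$ | $1$ | $(p,\,-(p+e)/2)$ |
| zeros of $T$ with $z^2\ne1$ | $n-1$ | $(1,0)$ |
| zeros of $h^2$ | $e$ | $(0,1)$ |
| $z^2=1$ | $1$ | $(-n,\,p-n)$ |

The row totals are the inner normals of the Newton polygon of $C$, weighted by the lattice lengths of the edges.

Since $\lambda>n$ and $\mu>e$, (2) shows that no normal of the polygon lies between $\nu_0$ and $\nu_1$, or between $\nu_0$ and $\nu_2$. So the circumscribed triangle with normals $\nu_0,\nu_1,\nu_2$ has the same $\nu_0$-side as the polygon, of lattice length $(p-1)/2$. For the triangle of $\mathcal O(d)$ this length is $d/ab$. Thus the curve has degree $ab(p-1)/2=mN$.

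The table shows that $x_1$ has degree $m$. Wherever $x_1=1$, the function $Z$ is regular, so $\operatorname{ord}(x_2-1)\ge\operatorname{ord}(x_1-1)$ by (1). Hence the multiplicity at $(1,1)$ is exactly $m$. ∎

Therefore $C^2=0$, and $\Lambda=NH-E$ is nef.

## 3. Reduction to a statement about valuations

Let
$$\mathcal A=K[y,z]\Big[\frac1{\rho\, y\,(y^2-1)(z^2-1)}\Big].$$
Define five monomial valuations on $K(y,z)$.

- $\mathrm{val}_1,\mathrm{val}_2,\mathrm{val}_3$ give $z-1$ weight $1$, and give $y-1$ weight $\lambda,\ 2p,\ -p$ respectively.
- $\mathrm{val}_4,\mathrm{val}_5$ give $1/z$ weight $1$, and give $y$ weight $-\mu,\ p$ respectively.

**Lemma 3.** *If $\varphi$ is regular on $S\setminus C$, then $\varphi\in\mathcal A$ and $\mathrm{val}_k(\varphi)\ge0$ for all $k$.*

*Proof.* It suffices to show that the relevant valuations have centres on $S$ not contained in $C$.

Away from $y=0$, the fibres of $(y,z)\mapsto(Z,T)$ are $\iota$-orbits, and $(x_1,Z)$ are coordinates on a chart of the blown-up torus. So every irreducible plane curve other than $y=0,\pm1$, $z=\pm1$, $\rho=0$ and $Z=0$ maps onto a curve different from $C$. The curve $Z=0$ maps onto the boundary divisor of $\nu_0$, because $x_2^2/x_1=T$ is nonconstant on it. Thus $\varphi\in\mathcal A$.

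For $k=1,4$, the vectors $(\mathrm{val}_kx_1,\mathrm{val}_kx_2)$ are those in (2). The centres lie in the one-dimensional torus orbits of $\nu_1$ and $\nu_2$. The curve $C$ misses these orbits, since its Newton polygon has no edge with these normals.

For $k=2,3,5$, both $x_1$ and $x_2$ have value $0$, and at least one has transcendental residue. The centres are the curves $x_2=1$, $x_1=1$ and $T=-1/4$ respectively. None of them is $C$. ∎

**Theorem 4.** *If $\varphi\in\mathcal A$ is $\iota$-invariant and $\mathrm{val}_k(\varphi)\ge0$ for all $k$, then $\varphi$ is constant.*

Sections 5 and 6 show that $\partial_z\varphi=\partial_y\varphi=0$. Then $\varphi^{1/p}$ satisfies the same hypotheses, and iteration proves Theorem 4.

*Proof of Theorem 1 from Theorem 4.* We may extend $K$ to its algebraic closure. In characteristic $p$, the class $\Lambda$ is nef, and $S\setminus C$ has only constant functions. Since $C\sim m\Lambda$, this gives $h^0(r\Lambda)\le1$ for all $r\ge1$, which proves (1).

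The space $[\mathfrak p^{(r)}]_d$ is the kernel of an integer matrix of Taylor coefficients. Its dimension in characteristic $0$ is therefore at most its dimension in characteristic $p$. So (1) holds in characteristic $0$ too.

By (1), effective classes have the form $r\Lambda+r'E$ with real $r,r'\ge0$. By Kleiman's criterion, $\Lambda+\epsilon E$ is ample for rational $0<\epsilon<1$.

Suppose the Cox ring has finitely many homogeneous generators, and let $x\in S$. Some monomial in the generators, of class proportional to $\Lambda+\epsilon E$, does not vanish at $x$. For small $\epsilon$, this monomial must involve a generator whose class is proportional to $\Lambda$. Hence the sections of positive multiples of $\Lambda$ have no common zero.

But $h^0(r\Lambda)\le1$ for all $r$ forces all these nonzero sections to have the same zero set. That set is nonempty because $\Lambda\cdot E=1$. This contradiction proves (2). ∎

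## 4. A counting lemma

Let $0\ne A\in\mathcal A$ satisfy $\iota A=\pm A$. Put
$$u=\frac{h(z)-y}{\kappa(z^2-1)^n},\qquad v=uz.$$
We can write uniquely
$$A=\rho^J(y^2-1)^g\,y^{g_0}(z^2-1)^s\,P,\qquad P=\sum_{l\ge0}P_l(z)u^l.$$
Here $P$ is not divisible by $\rho$, $y$ or $y\pm1$, and the polynomials $P_l$ do not all vanish at $z=1$. Put
$$M=\max_l(\deg P_l-l)\ge0.$$
We write $P(0,z)$ and $P(1,z)$ for the restrictions to $y=0$ and $y=1$.

**Expansion at $1$.** Expand $P$ in monomials $(z-1)^r(y-1)^i$. They all satisfy $r+ni\ge0$. For these weights, the initial form of $1-2nu$ is a nonzero multiple of $(y-1)/(z-1)^n$. So the monomials with $r+ni=0$ correspond to the powers $(1-2nu)^i$ occurring in $\sum_lP_l(1)u^l$. Call these $i$ the *$1$-exponents*.

**Expansion at $\infty$.** The monomials $z^{-r}y^j$ of $P$ satisfy $r-ej\ge-M$. Those with equality correspond to the powers $(1-ev)^j$ occurring in $\sum_l([z^{M+l}]P_l)v^l$. Call these $j$ the *$\infty$-exponents*.

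Define rational numbers
$$i^*=-\frac{\operatorname{ord}_{z=1}P}{n},\qquad j^*=\frac{M+\operatorname{ord}_{z=\infty}P}{e}.$$
Every $1$-exponent is at most $i^*$, and every $\infty$-exponent is at least $j^*$.

Let $d_0,d_1$ be the numbers of zeros of $P(0,z)$ and $P(1,z)$ in $\mathbb A^1\setminus\{\pm1\}$, with multiplicity. Put
$$r_0=\operatorname{ord}_1P(0,z),\qquad r_1=\operatorname{ord}_{-1}P(1,z),\qquad r_\infty=\operatorname{ord}_\infty P(1,z),$$
$$U_2=nJ+2pg+s+\operatorname{ord}_1P(1,z),\qquad U_5=-eJ+pg_0-2s+\operatorname{ord}_\infty P(0,z).$$

Define six linear forms $L_k(J,g,g_0,s,i,j)$ and six integers $W_k$ by the following table.

| | $J$ | $g$ | $g_0$ | $s$ | $i$ | $j$ | $W_k$ |
|---|---|---|---|---|---|---|---|
| $L_1$ | $n$ | $\lambda$ | $0$ | $1$ | $\theta$ | $0$ | $2b\sigma$ |
| $L_2$ | $n$ | $2p$ | $0$ | $1$ | $n$ | $-e$ | $3592743528$ |
| $L_3$ | $-p$ | $-2p$ | $-p$ | $1$ | $-p-n$ | $0$ | $1525562$ |
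| $L_4$ | $-\mu$ | $-2\mu$ | $-\mu$ | $-2$ | $0$ | $-\theta'$ | $a\sigma'$ |
| $L_5$ | $-e$ | $0$ | $p$ | $-2$ | $2n$ | $0$ | $7186368374$ |
| $L_6$ | $-e$ | $0$ | $p$ | $-2$ | $0$ | $p+e$ | $497555$ |

Put $w_k=W_k/(1876428\,p)$. Direct calculation gives the exact identities
$$\sum_kw_kL_k=0,\qquad w_4+w_6-w_2=1.\tag{3}$$
The weights are approximately
$$w_1=2.00010,\quad pw_2=1914.672,\quad pw_3=0.81301,$$
$$w_4=1.00002,\quad pw_5=3829.813,\quad pw_6=0.26516.$$

The next lemma bounds a weighted count of the zeros of $A$.

**Lemma 5.** *Suppose $\mathrm{val}_k(A)\ge\ell_k$ for $k\le5$, and put $\ell_6=\ell_5$. Define*
$$q_k=L_k(J,g,g_0,s,i^*,j^*)-\ell_k+\chi_kM,\qquad \chi=(0,1,0,-1,0,-1).$$
*Then all $q_k\ge0$, and*
$$M+\sum_kw_kq_k=\delta:=-\sum_kw_k\ell_k.\tag{4}$$
*Moreover, for every $1$-exponent $i$ and $\infty$-exponent $j$,*
$$q_1\ge\theta(i^*-i),\qquad q_4\ge\theta'(j-j^*),$$
$$q_2=(U_2-\ell_2)+d_1+(r_1+ni^*)+(r_\infty+M-ej^*),$$
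$$q_5=(U_5-\ell_5)+d_0+2(r_0+ni^*).$$
*Every summand in the last two formulas is nonnegative.*

*Proof.* Equation (4) follows from (3).

Put $\mathrm{val}_6=\mathrm{val}_5$. The first four entries of row $k$ are the values of $\mathrm{val}_k$ on $\rho,\ y^2-1,\ y,\ z^2-1$. So it remains to bound $\mathrm{val}_k(P)$ from above.

The monomials corresponding to $i$ and $j$ give
$$\mathrm{val}_1P\le\theta i,\qquad \mathrm{val}_4P\le-M-\theta'j.$$
A monomial of lowest order in $z-1$, respectively in $1/z$, gives
$$\mathrm{val}_3P\le-(p+n)i^*,\qquad \mathrm{val}_5P\le(p+e)j^*-M.$$
This proves the assertions about $q_1,q_3,q_4,q_6$.

Restriction to $y=1$ and $y=0$ gives $\mathrm{val}_2A\le U_2$ and $\mathrm{val}_5A\le U_5$. The formulas for $q_2$ and $q_5$ say that the divisors of $P(1,z)$ and $P(0,z)$ have degree zero. Finally, $r_0,r_1\ge-ni^*$ and $r_\infty\ge ej^*-M$, by the definitions and symmetry. ∎

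We also need a congruence. Suppose $J,g,g_0,s,i,j,t$ are integers with $pt=2ni-ej+M$. Define integers
$$\alpha_1=\frac{L_1-L_2-M}{\lambda}=g+i-\sigma(2g+t),\qquad \alpha_2=\frac{L_6-L_5-M}p=j-t.\tag{5}$$
Modulo $313$ we have $2\sigma\equiv1$, so $2n\alpha_1-e\alpha_2+M\equiv(p+n-1)t\equiv0$. That is,
$$74\alpha_1-73\alpha_2+M\equiv0\pmod{313}.\tag{6}$$

In both remaining sections we use the fact that a nonzero exact differential on a curve has no point of order congruent to $-1$ modulo $p$.

## 5. The derivative in $z$

**Proposition 6.** *Under the hypotheses of Theorem 4, $\partial_z\varphi=0$.*

Suppose $A=(z^2-1)\partial_z\varphi\ne0$. Lemma 5 applies with $\ell=(0,0,0,-1,-1)$, and
$$\delta=1+w_2+w_5<1.0001.$$
The leading coefficients of $A$ along $y=1$ and $y=0$ are $z^2-1$ times derivatives. Hence $U_2$, $U_5+1$ and $s+r_0$ are nonzero modulo $p$. In particular,
$$U_2\ge1,\qquad U_5\ge0.\tag{7}$$

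### Step 1: $M=0$

By (7), $q_2,q_5\ge1$. If $M\ge1$, then (4) forces $q_2=q_5=1$ and $q_1=q_3=0$. So $i^*$ is an integer and $r_0=-ni^*$. Now $q_3=0$ gives $s+r_0\equiv0$, a contradiction.

Thus $P$ is a polynomial in $u,v$ that does not vanish at the origin $O$. It is invariant under $\iota:(u,v)\mapsto(-u,v)$. Lemma 5 gives
$$d_0\le q_5<24500,\qquad d_1\le q_2<50000,\qquad i^*-i<2,\qquad j-j^*<6\tag{8}$$
for all $1$-exponents $i$ and $\infty$-exponents $j$.

### Step 2: a vector field on the $(u,v)$-plane

Put
$$\xi=u(z^2-1)\partial_z=u(1-2nv)\,\partial_u+(v-ev^2-u^2)\,\partial_v,$$
where $\partial_z$ keeps $y$ fixed. This field is tangent to the lines $v=u$ and $u=0$. It is also tangent to the projective plane curves $G_0,G_1$ given by $y=0,1$ and parametrized by $z$.

The parametrizations show the following.

- $G_0$ has degree $2n$ and has $e=2n-1$ smooth branches at $O$.
- $G_1$ has degree $n$ and has $n-1$ smooth branches at $O$.
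- On both curves, $z=\infty$ gives the point $(0,1/e)$.
- On $G_1$, $z=1$ gives the point $(1/2n,1/2n)$.

By Bézout's theorem, both curves are smooth away from $O$.

### Step 3: the zeros of $P$ on $G_0$ are cut out by a curve of small degree

*Claim. There are an $\iota$-invariant polynomial $D(u,v)$ of degree $d\le6$, with $D(O)\ne0$, and a constant $\gamma\in K$ such that*
$$\frac{\xi P}P=\frac{\xi D}D+2\gamma v\quad\text{on }G_0.\tag{9}$$
*Moreover,*
$$0\le\operatorname{ord}_1D(1,z),\ \operatorname{ord}_\infty D(1,z),\ \operatorname{ord}_\infty D(0,z)\le42.\tag{10}$$

As before, $D(0,z)$ and $D(1,z)$ denote restrictions to $y=0,1$. The proof is a variant of Max Noether's argument for linear series on plane curves.

Let $\psi=\xi P/P$. As a section of $\mathcal O_{G_0}(1)$, it is regular except for simple poles at the zeros counted by $d_0$. Since $\binom{222}2>24500$, some nonzero form of degree $220$ vanishes at these points. Every section of $\mathcal O_{G_0}(221)$ lifts to the plane. After cancelling common factors, we obtain
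$$\psi=Q/B\quad\text{on }G_0,$$
with coprime forms $Q,B$ of degrees $b_0+1$ and $b_0\le220$. If $\psi=0$ on $G_0$, take $B=1$.

Let $B_k$ be an irreducible factor of $B$, of degree $b_k$. Write $I_x$ for local intersection multiplicity.

At $O$, regularity of $\psi$ gives $Q\in(B_k,G_0)$ locally. So $I_O(B_k,G_0)\le I_O(B_k,Q)$.

At any other common zero $x\in G_0$ of $B_k$ and $Q$, the orders along $G_0$ satisfy $\operatorname{ord}_xQ\ge\max(1,\operatorname{ord}_xB-1)$. So $I_x(B_k,G_0)\le2I_x(B_k,Q)$.

Call the remaining points of $B_k\cap G_0$ *good*. Each is a simple pole of $\psi$ at which $B$ meets $G_0$ transversally. By Bézout, $B_k$ has at least $b_k(3828-2b_0)$ good points. Summing over $k$ shows that $B$ is reduced and
$$b_0(3828-2b_0)<24500.$$
Hence $b_0\le6$, and each $B_k$ has at least $3816\,b_k$ good points, all affine. Also $B_k(O)\ne0$, since otherwise $e\le I_O(B_k,Q)\le42$.

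Now dehomogenize. Comparing residues shows that the order of $P|_{G_0}$ at a good point is congruent to the value of $Q/\xi B$ there. If $B_k\nmid Q-l\,\xi B$, the order $l$ therefore occurs at no more than $7b_k$ good points. If this held for every order that occurs, we would get
$$d_0\ge7(1+2+\dots+545)>24500.$$
So $B_k\mid Q-m_k\,\xi B$ for some integer $0<m_k<24500$, and every good point on $B_k$ has order $m_k$.

Put $D=\prod B_k^{m_k}$. Then $3816\deg D\le d_0$, so $\deg D\le6$. By construction, $Q/B-\xi D/D$ is a polynomial of degree at most $1$. It vanishes at $O$ because $\xi$ does.

The fraction $Q/B$ is $\iota$-invariant on $G_0$, and hence everywhere, since its degree is small. So $\iota$ permutes the $B_k$ and preserves the $m_k$. Thus $D$ and the linear polynomial are invariant. This proves (9).

At each of the three points in (10), the restriction of $\xi D/D$ to the curve in question is regular. So is that of $Q/B$. Hence $\operatorname{ord}B_k\le\operatorname{ord}Q$ there, which gives $\operatorname{ord}B_k\le I(B_k,Q)\le7b_k$. This proves (10).

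### Step 4: restrictions of $R=P/D$

By (9), the function $\xi R/R-2\gamma v$ lies in the local ideal of $G_0$ at $O$. It therefore vanishes to order at least $e$ there.

Consider the following differentials on $G_1$, on $v=u$ and on $u=0$ respectively:
$$\frac{dR}R-\gamma\frac{d(z^2-1)}{z^2-1},\qquad \frac{dR}R-\frac{2\gamma\,du}{1-2nu},\qquad \frac{dR}R-\frac{2\gamma\,dv}{1-ev}.$$
Each has only simple poles and vanishes to order at least $e-1$ on every branch at $O$. By (8), the first has at most $50000+6n+3$ poles, far fewer than $(n-1)(e-1)$. The other two have at most $13$ poles. So all three are zero. The first expression is also zero on $G_0$, by (9).

Consequently, away from $z=\pm1,\infty$ on $G_0$ and $G_1$, all orders of $R$ are divisible by $p$. The same holds at the affine points of the two lines other than $u=1/2n$ and $v=1/e$. By (8), these orders have absolute value less than $p$, so they vanish.

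Up to constant factors we get
$$R|_{v=u}=(1-2nu)^i,\qquad R|_{u=0}=(1-ev)^j,$$
for integers $i,j$ with $\gamma=-ni$ and $2\gamma=-ej$ in $K$. From now on $i,j$ denote these integers. In particular, $t=(2ni-ej)/p$ is an integer.

The orders $\operatorname{ord}_1R(0,z)$, $\operatorname{ord}_{-1}R(1,z)$ and $\operatorname{ord}_\infty R(1,z)$ are congruent to $-ni$, $-ni$ and $ej$. By Lemma 5, (8) and $d\le6$, they differ from these numbers by less than $10^6$. So they equal them. Up to constants,
$$R(0,z)=(z^2-1)^{-ni},\qquad R(1,z)=(z+1)^{-ni}(z-1)^{ni-ej}.\tag{11}$$

### Step 5: the contradiction

Evaluate the $L_k$ at $(J,g,g_0,s,i,j)$. Since $P=RD$, some $1$-exponent is at most $i+d$, and $j+\deg(D|_{u=0})$ is an $\infty$-exponent. Also $i^*\ge-r_0/n$ and $j^*\le r_\infty/e$. Lemma 5 and (11) now give
$$\begin{aligned}
L_1&\ge-\theta d, & L_2&=U_2-\operatorname{ord}_1D(1,z),\\
L_3&\ge-(1+p/n)\operatorname{ord}_1D(0,z), & L_4&\ge-1+\theta'\deg(D|_{u=0}),\\
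L_5&=U_5-\operatorname{ord}_\infty D(0,z), & L_6&\ge-1-(1+p/e)\operatorname{ord}_\infty D(1,z).
\end{aligned}\tag{12}$$

On $G_0$, the function $u$ has a pole of order $n$ at $z=1$. The top homogeneous part of $D$ dominates there, so $\operatorname{ord}_1D(0,z)\le d-nd$. Hence
$$w_3L_3\ge0.812\,d,\qquad w_1L_1\ge-0.618\,d.$$

By (7), (10) and (12), the negative parts of $w_2L_2,\ w_4L_4,\ w_5L_5,\ w_6L_6$ total less than $1.01$. So (3) shows that each of $w_1L_1+w_3L_3$, $w_2L_2$, $w_5L_5$ and $w_6L_6$ is less than $1.01$. This yields
$$-2<L_1<1,\quad -42\le L_2<49500,\quad -42\le L_5<24800,\quad -\frac p{90}<L_6<3.81\,p.$$

Thus $-26\le\alpha_1\le0$ and $0\le\alpha_2\le3$. The integer $\alpha_2=j-t$ is even, because $pt=2ni-ej$. If $\alpha_2=2$, then (6) gives $\alpha_1\equiv205\pmod{313}$, which is impossible. So $\alpha_2=0$, and then $\alpha_1=0$.

It follows that $L_1=L_2$ is an integer. If $d=2,3$, then $L_1\ge0$. If $d=4,5,6$, then $L_1\ge-1$. Both contradict $w_1L_1+0.812\,d<1.01$. Hence $d\le1$ and $L_1=L_2=0$.

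Since $U_2\ge1$, the polynomial $D$ vanishes at $(1/2n,1/2n)$. Being invariant and linear, it is a multiple of $1-2nv$. It does not vanish at $(0,1/e)$. So (7) and (12) give, componentwise,
$$(L_1,\dots,L_6)\ge(0,\ 0,\ p+n,\ \theta'-1,\ 0,\ -1).$$
At the point $(-1,0,0,n,0,0)$, the six forms take the values $(0,0,p+n,\theta'-1,-1,-1)$. Both vectors of values satisfy (3), and all weights are positive. This is a contradiction. ∎

## 6. The derivative in $y$

**Proposition 7.** *Under the hypotheses of Theorem 4, $\partial_y\varphi=0$.*

Suppose $A=y(y^2-1)\partial_y\varphi\ne0$, and use the notation of Section 4 for this $A$. Lemma 5 applies with $\ell=(0,0,-2p,-2\mu,0)$. The $g$-column of (3) gives
$$\delta=2pw_3+2\mu w_4=\lambda w_1+2pw_2=7660.15\ldots\tag{13}$$

By Proposition 6, $\partial_zA=0$. Hence $J\equiv0$, and $\widetilde P=(z^2-1)^sP$ is a function of $y$ and $z^p$. Put
$$F(z)=\widetilde P(h(z),z)=(z^2-1)^sP_0(z).$$

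The completion of $K(y,z^p)$ along $\rho^p=0$ is $K(z)((\rho^p))$. Since $h$ is separable, we may choose the coefficient field to contain $y$. Then $\partial_y$ acts on coefficients as $d/dh$. Taking the leading coefficient of $\partial_y\varphi$ shows that
$$(h^2-1)^{g-1}h^{g_0-1}F\,dh\quad\text{is exact.}\tag{14}$$

### Step 1: the exponents are unique

All exponents of $z-1$, and of $1/z$, in the expansions of $\widetilde P$ are divisible by $p$. So for any $1$-exponent $i$ and $\infty$-exponent $j$, both $n(i^*-i)$ and $e(j-j^*)$ are divisible by $p$.

We have $w_1\theta p/n>30000$ and $w_4\theta'p/e>4582$. Lemma 5 therefore gives
$$i=i^*,\qquad \varepsilon:=e(j-j^*)/p\in\{0,1\}.$$
Two $\infty$-exponents are congruent modulo $p$, so $j$ is unique as well. In particular $\deg P_0=M$. Moreover,
$$s-ni\equiv0,\qquad ej-2s-M\equiv0.\tag{15}$$

### Step 2: $\psi=F'/(Fh')$ lies in $K(h)$

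Put $\beta=s-ni=\operatorname{ord}_{z=1}A$. A monomial $(z-1)^r(y-1)^{i'}$ of $\widetilde P$ with $r>\beta$ satisfies
$$r-\beta\ge p,\qquad (r-\beta)+\lambda(i'-i)\ge-q_1.$$
Hence
$$(r-\beta)+n(i'-i)\ge p(1-n/\lambda)-q_1=15126-q_1=:s_1.$$
So $F=(z-1)^\beta F_1(h)\,(1+O((z-1)^{s_1}))$ for some polynomial $F_1$. Since $\beta\equiv0$, the function $\psi$ agrees with an element of $K(h)$ to order $s_1-n$ at $z=1$. By symmetry, the same holds at $z=-1$.

At infinity, $\psi$ agrees with an element of $K(h)$ to order $e+s_\infty$. We may always take $s_\infty=0$. If $\varepsilon=0$, the same argument with $\mathrm{val}_4$ allows $s_\infty=\max(0,4582-q_4)$, because $p(1-e/\mu)>4582$.

If $\varepsilon=0$, then (4) gives $2M+q_1+q_4<15322$. If $\varepsilon=1$, it gives $2M+q_1<6158$. In both cases,
$$s_1+s_\infty>2M+n+1.\tag{16}$$

The extension $K(z)/K(h)$ has no proper intermediate field. Otherwise $h=h_1\circ h_2$ with nonlinear polynomials $h_1,h_2$. The fibre of $h_2$ over a finite critical point of $h_1$ would be a single point, $1$ or $-1$. Then $\deg h_2$ would divide both $n$ and $e$, which are coprime.

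Suppose $\psi\notin K(h)$. Let $z_1,\dots,z_e$ be the roots of $h(z)=y$. Then
$$\prod_{k\ne l}\big(\psi(z_k)-\psi(z_l)\big)$$
is a nonzero element of $K(y)$. We bound its orders from below.

- At each of $y=\pm1$, the $n(n-1)$ ordered pairs of ramified roots contribute at least $s_1/n-1$ each. The $2n(n-1)$ mixed pairs contribute at least $-1$ each.
- At infinity, all $e(e-1)$ pairs contribute at least $1+s_\infty/e$ each.
- Every other pole of $\psi$ is simple and lies at a zero of $P_0$. These poles contribute at least $-2(e-1)M$ in total.

The orders sum to zero, so $0\ge(e-1)(s_1+s_\infty-n-1-2M)$. This contradicts (16).

### Step 3: two cases remain

By Step 2, $dF/F$ is the pullback of a differential on the $y$-line. Since $\deg P_0<p$, comparing residues shows that $P_0$ has the same order at all unramified points of any fibre of $h$.

This order is zero over $y=0$ and $y=\pm1$. Otherwise one of the $p$-th powers $\widetilde P(0,z)$, $\widetilde P(1,z)$ would have at least $n-1$ distinct zeros in $\mathbb A^1\setminus\{\pm1\}$. That would make $d_0$ or $d_1$ at least $p(n-1)$, contradicting (4).

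This has three consequences.

1. By (14),
$$g\not\equiv0,\qquad g_0\not\equiv0.\tag{17}$$
2. The residue at $y=1$ is zero, so $s\equiv0$. By (15), $i\equiv0$ and $ej\equiv M$. Thus $t=(2ni-ej+M)/p$ is an integer.
3. The zeros of $P_0$ form pairs of full fibres $h=\pm y_0$. Since $M\le\delta<4e$, either $M=0$ or $M=2e$.

Evaluate the $L_k$ at $(J,g,g_0,s,i,j)$. Then
$$q_1=L_1\in\lambda\mathbb Z,\qquad q_2=L_2+M+p\varepsilon\in p\mathbb Z,$$
$$q_5=L_5\in p\mathbb Z,\qquad q_6=L_6-M-\frac{p(p+e)\varepsilon}e.$$

### Step 4: the case $M=2e$

Here $\sum w_kq_k<2.16$. So $\varepsilon=0$ and $q_1=q_2=q_5=0$. This gives $\alpha_1=0$ and $0\le\alpha_2\le8$. By (6), $\alpha_2=2$.

Since $j\equiv2$, we get $t\equiv0$. Then (5) gives $0=\alpha_1\equiv(1-2\sigma)g=-ag$. This contradicts (17).

### Step 5: if $M=0$, then $t\equiv0$

Scale $\varphi$ so that $P_0=1$. Since $s\equiv0$, we have $\partial_zP=0$. So $P-1$, being divisible by $\rho$, is divisible by $\rho^p$:
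$$P=1+P_p(z)u^p+\cdots.$$
We claim that $P_p'=0$. Otherwise $\partial_yP$ has order exactly $p$ along $\rho=0$. Consider
$$A^\sharp=y(y^2-1)\,(A/P)\,\partial_yP.$$
It has $J^\sharp=J+p$ and $\partial_zA^\sharp=0$. Lemma 5 applies to it with bounds $2\ell_k$, and hence with total $2\delta$.

The table of linear forms gives the identity
$$(p-1)a\,(s-ni-\tau J)=(p-1)(a+1)L_1+(p+e)L_2+2mL_3+(2m-e)L_5+eL_6,$$
where $\tau=pw_3/2=0.40650\ldots$. Write it as $s-ni-\tau J=\sum c_kL_k$. One checks that $0\le c_k\le2400\,w_k$.

Apply this to $A$ and to $A^\sharp$, each with its own $i^*,j^*$. In both cases $\sum c_kL_k$ differs from $\sum c_kq_k$ by less than $10^4$. Writing $\beta^\sharp=\operatorname{ord}_{z=1}A^\sharp$, we obtain from (4)
$$-10^4<\beta-\tau J<1.85\cdot10^7,\qquad -10^4<\beta^\sharp-\tau(J+p)<3.7\cdot10^7.$$
Since $\tau p=3.81\ldots\cdot10^7$, it follows that
$$1.9\cdot10^7<\beta^\sharp-\beta<7.6\cdot10^7<p.$$
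But $\beta$ and $\beta^\sharp$ are both divisible by $p$. This proves the claim.

The polynomial $P_p$ is odd, has degree at most $p$, and has zero derivative. So $P_p=\gamma z^p$ for some $\gamma\in K$. By Step 1,
$$P|_{v=u}=(1-2nu)^i,\qquad P|_{u=0}=(1-ev)^j,$$
with $i\equiv j\equiv0$. The coefficients of $u^p$ and $v^p$ give $\gamma=-2n(i/p)=-e(j/p)$ in $K$. Hence $t\equiv0$.

### Step 6: conclusion

Now $\alpha_2=j-t\equiv0$. By (4), $q_5<3p$ and $q_6<29000\,p$, so $|\alpha_2|<p$. Thus $\alpha_2=0$. Then $L_6=L_5<3p$, which forces $\varepsilon=0$.

Write $q_1=\lambda k_1$ and $q_2=pk_2$ with integers $k_1,k_2\ge0$. Then $\alpha_1=k_1-\sigma k_2$, and (6) gives $2k_1\equiv k_2\pmod{313}$. By (4) and (13), the pair $(k_1,k_2)$ is $(0,0)$ or $(1,2)$. In either case (5) gives $\alpha_1\equiv-ag$.

In the first case $g\equiv0$, contradicting (17).

In the second case $\alpha_1=-a$, so $g\equiv1$. By (13), $q_1$ and $q_2$ account for all of $\delta$, so $q_3=q_5=0$. Write $J=pJ'$ and $\beta=p\beta'$. Divide the equations $L_2=2p$, $L_5=0$ and $L_3=-2p$ by $p$, and reduce modulo $p$:
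$$nJ'+\beta'\equiv0,\qquad g_0\equiv eJ'+2\beta',\qquad \beta'\equiv g_0.$$
The first two give $g_0\equiv-J'$ and $\beta'\equiv ng_0$. The third then gives $(n-1)g_0\equiv0$, again contradicting (17). ∎

This completes the proofs of Theorems 4 and 1.
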